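\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Junctions of Allen--Cahn interfaces]{Junctions of Allen--Cahn interfaces in two dimensions: no triple points, and obstructions beyond balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We consider limit interfaces of the Allen--Cahn equation on surfaces and entire solutions in the plane. For limit interfaces, we prove that triple junctions never occur and that every junction of four arcs is a crossing of two geodesics. The multiplicities are arbitrary, and no stability or Morse index bound is assumed. For entire solutions, we show that the balancing condition on the directions of the ends is not sufficient for existence: for every $k\ge 3$, a nonempty open set of balanced configurations of $2k$ directions is realized by no solution. Both results follow from a tiling theorem for the convex polygon dual to a junction.
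\end{abstract}

\section{Introduction}

This paper studies the junctions formed by stationary Allen--Cahn interfaces in two dimensions. We work in two settings. The first is the singular limit $\eps\to0$ of
\begin{align}\label{1.1}
\eps^2\Delta_g u=W'(u),\qquad |u|\le 1,\qquad W(u)=\tfrac14(1-u^2)^2,
\end{align}
on a Riemannian surface $(M,g)$. The normalized energy measure of a solution is
\begin{align}
\mu=\frac1\sigma\Bigl(\frac\eps2|\nabla u|^2+\frac{W(u)}\eps\Bigr)dA,
\qquad \sigma=\int_{-1}^1\sqrt{2W}.
\end{align}
If the energies are locally bounded, these measures subconverge to the weight of a stationary integral varifold, called the limit interface \cite{HT00,G18}. By \cite{AA76} it is a locally finite net of geodesic arcs with integer multiplicities. Its tangent cone at a point has the form
\begin{align}\label{1.3}
C=\sum_{i=1}^n m_i\,[\R_+e_i],\qquad \sum_{i=1}^n m_ie_i=0,
\end{align}
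where the $m_i$ are positive integers and the $e_i$ are distinct unit vectors, listed counterclockwise. Throughout, a \emph{cone} is an object of the form \eqref{1.3}, and its \emph{mass} is $L(C)=\sum_i m_i$. We call $C$ \emph{proper} if $n\ge3$. A \emph{junction} is a point with a proper tangent cone.

The second setting is that of entire solutions with linear energy growth:
\begin{align}\label{1.4}
\Delta u=W'(u)\ \text{ in }\R^2,\qquad |u|\le1,\qquad \sup_{R>0}R^{-1}\mu(B_R)<\infty .
\end{align}
Here $\eps=1$. As $R\to\infty$, the energy measures of $u(R\,\cdot)$ converge to a unique cone, the blow-down of $u$ \cite{W17}. The $2k$-ended solutions of \cite{DKP13} belong to this class. Their blow-down consists of $2k$ rays of multiplicity one, and \eqref{1.3} is then the balancing condition for the ends (see \cite{Gui08}).

In both settings the basic question is which cones occur. Besides balancing, there is the parity constraint that $L(C)$ be even, because the phase changes exactly across the rays of odd multiplicity \cite{HT00}. This excludes the simple Y. It does not exclude the Y of multiplicity two, or the triple junction with multiplicities $3,4,5$.

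More is known under additional hypotheses. Tonegawa \cite{T05} showed that stable solutions produce no junctions. Mantoulidis \cite{M21} showed that solutions of Morse index at most one produce at most one junction, a simple crossing. For the sine-Gordon potential, Liu and Wei \cite{LW22} used integrability to classify the entire solutions of finite index, whose ends come in opposite pairs. Chodosh and Mantoulidis \cite{CM23} deduced that, for this potential, limit interfaces of bounded index are unions of immersed geodesics.

On the side of existence, every balanced configuration of four distinct directions is realized by an entire solution \cite{KLP12}. Solutions with $2k$ ends have been constructed near nearly parallel lines \cite{DKPW10} and near generic arrangements of $k$ lines \cite{KLPW15}. Farina \cite[Question 10]{F26} asks whether the cones he calls Pythagorean are realized. To our knowledge, it has remained open for the potential in \eqref{1.1} whether a limit interface can have a triple junction, and whether every balanced configuration of $2k$ distinct directions is realized. We answer both questions in the negative. The table compares our results with what balancing and parity allow.

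\begin{table}[!h]
\centering
\renewcommand\arraystretch{1.6}
\begin{tabular}{|l|l|l|}
\hline
 & Balancing and parity allow & Allen--Cahn allows\\
\hline
Junction of three arcs & infinitely many cones & none\\
\hline
Junction of four arcs & non-opposite directions & only crossings\\
\hline
$2k$ distinct ends, $k\ge3$ & every balanced configuration & an open set is omitted\\
\hline
\end{tabular}
\end{table}

We now give the precise statements, beginning with limit interfaces.

\begin{thm}[Junctions of limit interfaces]\label{thm1}
Let $(M,g)$ be a smooth Riemannian surface without boundary. Let $u_j$ solve \eqref{1.1} with $\eps_j\to0$ and locally bounded energy. Let \eqref{1.3} be the tangent cone at a junction of a limit interface. Denote by $\alpha_i$ the counterclockwise angle from $e_i$ to $e_{i+1}$, with indices modulo $n$. Then:
\begin{enumerate}
\item \underline{The angle inequality}. For every $i$,
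\begin{align}\label{1.5}
\alpha_{i-1}+\alpha_i\le\pi .
\end{align}
\item \underline{No triple junctions}. We have $n\ge4$. If $n=4$, the junction is a transversal crossing of two geodesics, each of constant multiplicity.
\item \underline{Junctions of mass six}. If $L(C)=6$, then either $C$ has six rays of multiplicity one, or the junction is a crossing of a double geodesic with a simple one.
\end{enumerate}
\end{thm}

\begin{rem}
Equality holds in \eqref{1.5} for a crossing, so the inequality is sharp. Part (2) shows, for example, that the theta net and the tetrahedral net on the round sphere are not limit interfaces, whatever their multiplicities.
\end{rem}

Our second result concerns entire solutions. Let $\mathcal B_{2k}$ be the set of $2k$-tuples of pairwise distinct unit vectors with sum zero. We say that $(e_i)\in\mathcal B_{2k}$ is \emph{realized} if some solution of \eqref{1.4} has blow-down $\sum_i[\R_+e_i]$.

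\begin{thm}[Balancing is not sufficient]\label{thm2}
Let $k\ge3$. Then $\mathcal B_{2k}$ has a nonempty open subset in which no configuration is realized. More precisely, let $(e_i^0)_{i=1}^{2k}$ be unit vectors, possibly repeated, such that $\sum_i[\R_+e_i^0]$ is a proper cone violating \eqref{1.5}. Then there is $\delta>0$ such that no $(e_i)\in\mathcal B_{2k}$ with $\max_i|e_i-e_i^0|<\delta$ is realized.
\end{thm}

By \cite{KLP12}, the restriction $k\ge3$ cannot be removed.

Both theorems come from one structural result. A proper cone $C$ determines, up to translation, a convex polygon $P(C)$ whose sides have outer normals $e_i$ and lengths $m_i$. The perimeter of $P(C)$ is $L(C)$, and its interior angles are $\pi-\alpha_i$. A side always means a maximal boundary segment, so every interior angle is less than $\pi$. A \emph{tiling} of a polygon is a representation as a finite union of convex polygons with disjoint interiors.

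\begin{thm}[The tiling theorem]\label{thm3}
Let $C$ be a proper cone. Assume that $C$ is a tangent cone of a limit interface as in Theorem \ref{thm1}, or a limit of blow-downs of solutions of \eqref{1.4}. Then $P(C)$ has a tiling in which every tile is the polygon of the blow-down of a solution of \eqref{1.4}. Every such tile has an even number of sides, all of length one.
\end{thm}

\begin{rem}
The passage from the stress tensor to a convex function is the classical Airy construction. In the Allen--Cahn setting it appears in Smyrnelis \cite{S15} and Wang \cite{W17}. The duality between planar networks and subdivisions of polygons goes back to Maxwell's reciprocal figures. What we add is a blow-up that preserves the polygon, and an angle inequality that passes from the tiles to their union.
\end{rem}

\begin{rem}
We do not determine the exact set of realized configurations, and the number $\delta$ in Theorem \ref{thm2} comes from compactness. Junctions with five or more arcs are constrained by Theorem \ref{thm3} but are not classified. We make no claim in higher dimensions.
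\end{rem}

Section 2 collects the known facts that we need and treats entire solutions and planar networks. Section 3 contains the blow-up argument and proves Theorem \ref{thm3}. Section 4 proves the angle inequality and deduces Theorems \ref{thm1} and \ref{thm2}.

\section{Entire solutions and planar networks}

\subsection{Properties of diffuse interfaces}
In isothermal coordinates $g=\lambda|dx|^2$, equation \eqref{1.1} reads
\begin{align}\label{2.1}
\eps^2\Delta u=\lambda W'(u),\qquad |u|\le1 .
\end{align}
We write $\mu=\rho\,dx$ and set
\begin{align}
\rho=\frac1\sigma\Bigl(\frac\eps2|\nabla u|^2+\frac\lambda\eps W(u)\Bigr),\qquad
T=\rho\,\mathrm I-\frac\eps\sigma\nabla u\otimes\nabla u,\qquad
\Theta(x,r)=\frac{\mu(B_r(x))}{r}.
\end{align}
A direct computation gives $\dv T=(\sigma\eps)^{-1}W(u)\nabla\lambda$. Hence
\begin{align}\label{2.3}
|\dv T|\le|\nabla\log\lambda|\,\rho .
\end{align}
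The \emph{dilation at scale $s$} of $u$ is $u(s\,\cdot)$. It solves \eqref{2.1} with $\eps/s$ and $\lambda(s\,\cdot)$, and $\Theta$ is invariant under this operation.

Suppose $\frac12\le\lambda\le2$. Where $|u|\ge\frac34$, the function $w=1-|u|$ satisfies $\eps^2\Delta w\ge\frac12w$. The comparison principle and the interior gradient estimate therefore give, for $r\ge\eps$,
\begin{align}\label{2.4}
|u|\ge\tfrac34\ \text{ on }B_r(x)\quad\Longrightarrow\quad |T(x)|\le A\,\eps^{-1}e^{-cr/\eps}.
\end{align}
Here and below, $A$ and $c$ denote positive constants.

A sequence of solutions $u_j$ of \eqref{2.1} is called \emph{flattening} if the domains exhaust $\R^2$, $\eps_j\to0$, $\lambda_j\to1$ in $C^\infty_{\mathrm{loc}}$, and the $\mu_j$ are locally bounded. A \emph{network} is a stationary integral $1$-varifold $V$ in $\R^2$. By \cite{AA76} it is a locally finite union of straight edges with integer multiplicities. We write $\|V\|$ for its weight and $T_V=\tau\otimes\tau\,\|V\|$, where $\tau$ is a unit tangent. Stationarity means that $\dv T_V=0$.

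The next proposition is due to Hutchinson and Tonegawa \cite{HT00}. For Riemannian metrics, including convergent sequences of metrics, see \cite[Appendix B]{G18} and \cite{M21}.

\begin{prop}[Known facts on the singular limit]\label{p1}
Every flattening sequence has a subsequence for which the following statements are true.
\begin{enumerate}
\item There is a network $V$ with $\mu_j\to\|V\|$ and $T_j\to T_V$ as Radon measures.
\item Off the support of $V$, the $u_j$ converge locally uniformly to a locally constant function with values $\pm1$. If $\lambda_j\equiv1$, this function changes sign exactly across the edges of odd multiplicity.
\item If $V$ is a cone, then for every $\Lambda>0$,
\begin{align}\label{2.5}
\Theta_j(x,r)\le\Theta_j(x,R)+o(1)\qquad\text{uniformly for }|x|\le\Lambda,\ \ 0<r\le R\le\Lambda .
\end{align}
\end{enumerate}
\end{prop}

Part (3) is a rescaled form of the almost monotonicity formula $\Theta(x,r)\le e^{AR}\Theta(x,R)+AR$ of these papers, stated there for small geodesic balls. Apply that formula to the dilations at a fixed large scale $\Lambda'$. They converge to the same cone, so $A$ does not depend on $\Lambda'$, and the error is $O(\Lambda/\Lambda')$. Geodesic and Euclidean distances agree up to a factor $1+o(1)$. Letting $\Lambda'\to\infty$ gives \eqref{2.5}.

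We call a cone \emph{attainable} if it is the limit of a flattening sequence. A diagonal argument shows that the following cones are attainable:
\begin{itemize}
\item the tangent cones of a limit interface on a surface (use isothermal coordinates with $\lambda=1$ at the point);
\item the tangent cones of the limit of a flattening sequence;
\item the blow-downs of solutions of \eqref{1.4};
\item the limits of attainable cones.
\end{itemize}

\subsection{Definition and properties of the convex potential}
For a symmetric $2\times2$ matrix $T$, put $\cof T=(\operatorname{tr}T)\mathrm I-T$. For a compact convex set $P$, let $h_P$ be its support function. Let $P_e=\{p\in P:\ p\cdot e=h_P(e)\}$ be its face in the direction $e$.

For a proper cone $C$, the gradient of $h_{P(C)}$ jumps by $m_ie_i^\perp$ across $\R_+e_i$. Thus
\begin{align}\label{2.6}
D^2h_{P(C)}=\cof T_C .
\end{align}

\begin{lem}\label{l1}
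Let $T$ be a divergence-free Radon measure on $\R^2$ with values in the positive semidefinite matrices, and assume $\operatorname{tr}T(B_R)\le AR$ for all $R$. Then there is a convex Lipschitz function $F$, unique up to affine functions, with $D^2F=\cof T$. The set $P=\overline{\partial F(\R^2)}$ is compact and convex, and:
\begin{enumerate}
\item $R^{-1}F(R\,\cdot)\to h_P$ locally uniformly as $R\to\infty$;
\item if $|x_l|\to\infty$, $x_l/|x_l|\to e$ and $p_l\in\partial F(x_l)$, then every limit point of $(p_l)$ lies in $P_e$.
\end{enumerate}
\end{lem}

\begin{proof}
The matrix $\cof T$ is symmetric, positive semidefinite and has curl-free rows. It is therefore the Hessian of a convex function $F$. Subtract a supporting affine function, so that $F\ge0=F(0)$. The mean of $F$ over $\partial B_R$ equals $\int_0^R(2\pi r)^{-1}\Delta F(B_r)\,dr\le AR/(2\pi)$. Since $F$ is nonnegative and subharmonic, it grows at most linearly. Being convex, it is Lipschitz.

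The set $P$ is the closure of the domain of the Legendre transform of $F$, and $h_P$ is the recession function of $F$. This gives (1). For (2), let $q\in\partial F(y)$. Then $(p_l-q)\cdot(x_l-y)\ge0$. Dividing by $|x_l|$, we see that each limit point $p$ satisfies $p\cdot e\ge q\cdot e$.
\end{proof}

We apply Lemma \ref{l1} to two kinds of objects. The first is a network with linear mass growth. The second is a solution of \eqref{1.4}. For such a solution $\dv T=0$, and
\begin{align}\label{2.7}
\sigma D^2F=\sigma\cof T=\nabla u\otimes\nabla u+\Bigl(W(u)-\tfrac12|\nabla u|^2\Bigr)\mathrm I .
\end{align}
This is positive semidefinite by Modica's inequality $\frac12|\nabla u|^2\le W(u)$, which holds for bounded entire solutions \cite{M85}.

In both cases the dilations at scales $R\to\infty$ subconverge to a network, by Allard's compactness theorem or by Proposition \ref{p1}. By Lemma \ref{l1}(1), the limit has stress $\cof D^2h_P$. So it is unique and dilation invariant. It is therefore a cone (possibly zero), the \emph{blow-down}. If the blow-down $C$ is proper, then \eqref{2.6} shows that $P$ is a translate of $P(C)$.

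\subsection{The polygon of an entire solution}
Wang \cite{W17} proved that the blow-down has multiplicity one when the Morse index is finite. The solutions produced in Section 3 carry no a priori index bound, so we need an argument that does not use one.

\begin{prop}\label{p2}
Let $u$ solve \eqref{1.4} and have a proper blow-down $C$. Then $P(C)$ has an even number of sides, all of length one.
\end{prop}

\begin{proof}
Fix a side of $P=P(C)$, of length $m$. After a rotation and the addition of a linear function to $F$, we may assume that this side is $\{0\}\times[0,m]$ and that $P\subset\{p_1\le0\}$. Write points of $\R^2$ as $(x,y)$. Choose $a>0$ so small that the sector $|y|\le2ax$ contains no other ray of $C$.

By Proposition \ref{p1}(2), outside a large ball we have $|u|\ge\frac34$ in a small sector around each of the two rays $z_\pm(t)=t(1,\pm a)$. By \eqref{2.4}, $|D^2F(z_\pm(t))|\le Ae^{-ct}$. It follows that the tangent planes of $F$ at $z_\pm(t)$ converge as $t\to\infty$. By Lemma \ref{l1}(2), the limiting gradients are $(0,m)$ and $(0,0)$. Since $F$ lies above its tangent planes, there are constants $c_\pm$ with
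\begin{align}\label{2.8}
F(x,y)\ge\max\{c_-,\ my+c_+\}\qquad\text{on }\R^2 .
\end{align}

We also have $\partial_xF\le0$. Hence, as $t\to\infty$, $F(x+t,y)$ decreases locally uniformly to a convex function $f(y)$. By \eqref{2.8},
\begin{align}\label{2.9}
\int_\R f''=f'(+\infty)-f'(-\infty)\ge m .
\end{align}
Along a sequence $t\to\infty$, the translates $u(x+t,y)$ converge in $C^2_{\mathrm{loc}}$ to an entire solution $v$. Then \eqref{2.7} holds with $(u,F)$ replaced by $(v,f)$. Its first diagonal entry reads
\begin{align}
(\partial_xv)^2+\Bigl(W(v)-\tfrac12|\nabla v|^2\Bigr)=0 .
\end{align}
Both terms are nonnegative, so $v=v(y)$ and $(v')^2=2W(v)$. Thus $v$ is either $\pm1$ or a translate of $\pm\tanh(y/\sqrt2)$. The second diagonal entry gives $\int f''=\sigma^{-1}\int(v')^2\le1$. Together with \eqref{2.9}, this forces $m=1$.

By Proposition \ref{p1}(2), the limiting phase now changes sign across every ray of $C$. So the number of rays is even.
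\end{proof}

\subsection{The polygon of a network}

\begin{prop}\label{p3}
Let $V$ be a network with linear mass growth and a proper blow-down $C$. Then $V$ has finitely many junctions, and $P(C)$ is tiled by translates of the polygons of their tangent cones.
\end{prop}

\begin{proof}
Let $F$ and $P$ be given by Lemma \ref{l1}. The function $F$ is affine on each component of the complement of $V$. Across an edge of multiplicity $n$, its gradient jumps by $n$ times a unit normal. At a junction $z$, the set $\partial F(z)$ is a translate of the polygon of the tangent cone.

We first show that each direction $e$ lies in an open sector containing no junction outside a large ball. Suppose that $P_e$ is a vertex. By Lemma \ref{l1}(2), in a small sector and far from the origin, all subgradients lie within distance $\frac13$ of $P_e$. Since gradient jumps have length at least one, no edge meets this region. There $\nabla F$ is constant, and it equals the vertex $P_e$.

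Suppose instead that $P_e$ is a side. Normalize so that $e=(1,0)$ and $P_e=\{0\}\times[0,m]$, and choose $a$ as in the proof of Proposition \ref{p2}. By the previous case, for large $x$,
\begin{align}
\nabla F(x,-ax)=(0,0),\qquad \nabla F(x,ax)=(0,m).
\end{align}
Fix $\eta\in(0,1)$ with $m<(m+1)\sqrt{1-\eta^2}$. By Lemma \ref{l1}(2), all subgradients satisfy $|p_1|\le\eta/2$ on $S=\{|y|\le ax,\ x>R\}$ if $R$ is large. So each edge meeting $S$ has a unit normal $\nu$ with $\nu_2\ge\sqrt{1-\eta^2}$.

Take a vertical cross-section of $S$ that avoids the junctions. Let it cross edges with multiplicities $n_l$ and upward normals $\nu^l$. Summing the gradient jumps gives $\sum_ln_l\nu_2^l=m$. Hence
\begin{align}
m\le\sum_ln_l\le\frac m{\sqrt{1-\eta^2}}<m+1 .
\end{align}
Thus $\sum_ln_l=m$ and $\nu^l=(0,1)$ for every $l$. All edges in $S$ are therefore horizontal, and $S$ contains no junction. By compactness of the circle and local finiteness, $V$ has finitely many junctions.

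Every interior point of $P$ is a subgradient of $F$ at some point. The points that are not junctions contribute only countably many segments and points. So the finitely many closed polygons $\partial F(z)$, with $z$ a junction, cover a dense subset of $P$ and hence all of $P$. Their interiors are disjoint by the monotonicity of $\partial F$.
\end{proof}

\section{The tiling theorem}

The cones in Theorem \ref{thm3} are attainable. In view of Proposition \ref{p2}, Theorem \ref{thm3} is a consequence of the following statement.

\begin{thm}[Tiling of attainable cones]\label{thm4}
Let $C$ be an attainable proper cone. Then $P(C)$ has a tiling in which every tile is the polygon of the blow-down of a solution of \eqref{1.4}.
\end{thm}

The proof is an induction on the mass. The inductive step is the following dichotomy.

\begin{prop}\label{p4}
Let $C$ be an attainable proper cone of mass $L$. Then at least one of the following is true.
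\begin{enumerate}
\item $C$ is the blow-down of a solution of \eqref{1.4}.
\item $C$ is the blow-down of a network with linear mass growth, whose tangent cones are all attainable and have mass at most $L-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(u_j)$ be a flattening sequence converging to $C$. We pass to subsequences without relabeling.

\medskip
\noindent\emph{Step 1: choice of the scale.}
Let $r_j$ be the least $r>0$ such that $\Theta_j(x,r)\ge L-\frac12$ for some $x\in\overline{B_1}$, and let $x_j$ be a corresponding center. Since $\Theta_j(0,r)\to L$ for each fixed $r$, we have $r_j\to0$. Interior estimates give $\rho_j\le A/\eps_j$ on $B_2$, so $r_j\ge c\,\eps_j$.

We claim that $x_j\to0$. Since $C$ is proper, $m_i=|\sum_{l\ne i}m_le_l|<L-m_i$, and so $2m_i\le L-1$. If $x_j\to x\ne0$, then $\limsup_j\Theta_j(x_j,R)\le L-1$ for some small fixed $R$. This contradicts \eqref{2.5}.

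We may therefore translate $x_j$ to the origin without changing the limit $C$. We then have
\begin{align}\label{3.1}
\Theta_j(0,r_j)=L-\tfrac12,\qquad
\Theta_j(x,r)\le L-\tfrac12\quad\text{for }|x|\le\tfrac12,\ r\le r_j .
\end{align}

\medskip
\noindent\emph{Step 2: the limit at scale $r_j$.}
By \eqref{2.5} and \eqref{3.1}, for each fixed $K\ge1$,
\begin{align}\label{3.2}
L-\tfrac12-o(1)\le\Theta_j(0,Kr_j)\le L+o(1).
\end{align}
The numbers $\eps_j/r_j$ are bounded, so we may assume that they converge.

If the limit is positive, the dilations at scale $r_j$ converge locally smoothly to an entire solution. Up to a fixed dilation, it solves \eqref{1.4}. If the limit is zero, these dilations form a flattening sequence and converge to a network with linear mass growth. The tangent cones of this network are attainable. By \eqref{3.1} their masses are at most $L-\frac12$, hence at most $L-1$.

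In either case, let $C_\infty$ be the blow-down of the limit. It remains to prove that $C_\infty=C$. By \eqref{3.2}, the integer $L(C_\infty)$ lies in $[L-\frac12,L]$. Thus $L(C_\infty)=L$, which means that
\begin{align}\label{3.3}
\lim_{K\to\infty}\lim_{j\to\infty}\Theta_j(0,Kr_j)=L .
\end{align}

\medskip
\noindent\emph{Step 3: intermediate scales.}
Call a sequence $(s_j)$ \emph{intermediate} if $s_j\le1$ and $s_j/r_j\to\infty$. In that case $\eps_j/s_j\to0$. By \eqref{2.5} and \eqref{3.3}, $\Theta_j(0,Rs_j)\to L$ for every $R>0$. Hence the dilations at scales $s_j$ subconverge to a network with constant density ratio at the origin. By the monotonicity formula for stationary varifolds, this network is a cone of mass $L$.

The cone $C_\infty$ arises in this way from $s_j=K_jr_j$, with $K_j\to\infty$ slowly enough. So it suffices to show that $C$ is the only cone arising from intermediate scales.

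Fix $\chi\in C_c^\infty((\frac12,1))$ with $\chi\ge0$ and $\int\chi=1$. Let $\nu_{j,s}$ be the image of the measure $s^{-1}\chi(|x|/s)\mu_j$ under the map $x\mapsto x/|x|$. It depends continuously on $s$. For a cone \eqref{1.3}, the corresponding measure is $\nu_C=\sum_im_i\delta_{e_i}$. Let $d$ be the bounded Lipschitz distance between measures on the circle.

Put $\gamma=\min_i\alpha_i$. Because multiplicities are integers, all small $\eta>0$ have the following property:
\begin{itemize}
\item[$(*)$] If $C'$ is a cone with $d(\nu_{C'},\nu_C)\le\eta$, then each ray of $C'$ lies within angle $\gamma/4$ of some $e_i$, and the rays near $e_i$ have total multiplicity $m_i$.
\end{itemize}

Suppose that a cone $C''\ne C$ arises from intermediate scales $s_j''$. Fix $\eta<d(\nu_{C''},\nu_C)$ satisfying $(*)$. Since $\nu_{j,1}\to\nu_C$, continuity provides $s_j\in(s_j'',1)$ with
\begin{align}\label{3.4}
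d(\nu_{j,s_j},\nu_C)=\eta,\qquad d(\nu_{j,s},\nu_C)\le\eta\quad\text{for }s_j\le s\le1 .
\end{align}
Let $C'=\sum_lm_l'[\R_+e_l']$ be a limit at the scales $s_j$. Then $d(\nu_{C'},\nu_C)=\eta$, so $C'\ne C$.

\medskip
\noindent\emph{Step 4: conservation of force.}
Let $\ell$ be the bisector of the angle between two consecutive rays of $C$. We claim that, for large $j$,
\begin{align}\label{3.5}
|u_j|\ge\tfrac34\quad\text{on }\{x:\ s_j/4\le|x|\le2,\ \angle(x,\ell)\le\gamma/8\}.
\end{align}
If this fails at points $y_j$, dilate at the scales $t_j=\min\{\max\{|y_j|,s_j\},1\}\in[s_j,1]$. By \eqref{3.4} and $(*)$, every ray of a limit cone makes an angle at least $\gamma/4$ with $\ell$. The points $y_j/t_j$ therefore stay in a compact set disjoint from that cone. This contradicts Proposition \ref{p1}(2).

From \eqref{3.5} and \eqref{2.4} we obtain
\begin{align}\label{3.6}
\int_{\ell\cap\{s_j/2\le|x|\le1\}}|T_j|\,d\mathcal H^1\le Ae^{-cs_j/\eps_j}\longrightarrow0 .
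\end{align}
Let $S_i$ be the sector around $e_i$ bounded by the two adjacent bisectors, and define
\begin{align}
\phi_j(x)=\int_0^{|x|}\bigl(s_j^{-1}\chi(t/s_j)-\chi(t)\bigr)\,dt .
\end{align}
Then $0\le\phi_j\le1$, and $\phi_j$ is supported in $\{s_j/2\le|x|\le1\}$. The divergence theorem, \eqref{2.3} and \eqref{3.6} give
\begin{align}
\Bigl|\int_{S_i}T_j\nabla\phi_j\,dx\Bigr|
\le\int_{\partial S_i}\phi_j|T_j|\,d\mathcal H^1+\mu_j(B_1)\sup_{B_1}|\nabla\log\lambda_j|\longrightarrow0 .
\end{align}
We compute the limit of the integral on the left by Proposition \ref{p1}(1), applied at the scales $s_j$ and $1$. Neither $C'$ nor $C$ has a ray on $\partial S_i$, so
\begin{align}
\sum_{e_l'\in S_i}m_l'e_l'=m_ie_i .
\end{align}
By $(*)$ we also have $\sum_{e_l'\in S_i}m_l'=m_i$. Equality in the triangle inequality now forces $e_l'=e_i$ for every $e_l'\in S_i$. Since $i$ is arbitrary, $C'=C$. This contradiction completes the proof.
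\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Assume that the statement holds for all masses less than $L(C)$, and apply Proposition \ref{p4}. In case (1), $P(C)$ is itself a tile of the required kind. In case (2), Proposition \ref{p3} tiles $P(C)$ by finitely many polygons of attainable proper cones of smaller mass. Each of these has a tiling of the required kind by the inductive hypothesis.
\end{proof}

\section{The angle inequality and its consequences}

\subsection{Two lemmas on polygons}
We say that a convex polygon has \emph{property} (A) if, for each side, the interior angles at its two endpoints add up to at least $\pi$. For the polygon $P(C)$, property (A) is exactly \eqref{1.5}.

\begin{lem}\label{l2}
A convex polygon with an even number of sides, all of length one, has property \textup{(A)}.
\end{lem}

\begin{proof}
We use a classical fact (Problem 1 of the 1973 International Mathematical Olympiad): the sum of an odd number of unit vectors in a closed half-plane has length at least one. To see this, order the vectors by angle as $w_{-q},\dots,w_q$. The angles from $w_{-i}$ to $w_0$ and from $w_0$ to $w_i$ add up to at most $\pi$. Hence $(w_{-i}+w_i)\cdot w_0\ge0$, and so $w_0\cdot\sum_iw_i\ge1$.

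Now let $v_1,\dots,v_{2k}$ be the side vectors of the polygon in cyclic order. Let $a,b\in(0,\pi)$ be the exterior angles at the two ends of $v_2$. Suppose that (A) fails at this side, so that $a+b>\pi$. Then
\begin{align}\label{4.1}
|v_1+v_2+v_3|^2=1+8\cos\frac a2\,\cos\frac b2\,\cos\frac{a+b}2<1 .
\end{align}
The remaining vectors $v_4,\dots,v_{2k}$ are odd in number. Their directions span an angle less than $2\pi-(a+b)<\pi$. So their sum has length at least one. But this sum equals $-(v_1+v_2+v_3)$, which contradicts \eqref{4.1}.
\end{proof}

\begin{lem}\label{l3}
Let a convex polygon $P$ be tiled by convex polygons.
\begin{enumerate}
\item If every tile has property \textup{(A)}, then so does $P$.
\item If every tile is a parallelogram, then $P$ is centrally symmetric.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a side $S$ of $P$, with interior angles $\beta$ at its left end and $\beta'$ at its right end. It is partitioned, from left to right, into sides of tiles $Q_1,\dots,Q_q$. Let $\beta_l$ and $\beta_l'$ be the angles of $Q_l$ at the left and right ends of its side. By assumption, $\beta_l+\beta_l'\ge\pi$. The tiles lie in $P$ and have disjoint interiors, so
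\begin{align}
\beta_1\le\beta,\qquad\beta_q'\le\beta',\qquad\beta_l'+\beta_{l+1}\le\pi\quad(1\le l<q).
\end{align}
Therefore
\begin{align}
\beta+\beta'\ge\sum_{l=1}^q(\beta_l+\beta_l')-\sum_{l=1}^{q-1}(\beta_l'+\beta_{l+1})\ge q\pi-(q-1)\pi=\pi .
\end{align}

(2) For a unit vector $e$, let $\varphi_e(Q)$ be the length of the face $Q_e$ minus the length of the face $Q_{-e}$. Boundary pieces interior to $P$ cancel in pairs, so $\varphi_e(P)$ is the sum of $\varphi_e$ over the tiles. This sum is zero when the tiles are parallelograms. Thus each side of $P$ has an opposite side of the same length.
\end{proof}

\subsection{Proofs of the main theorems}
Theorem \ref{thm4}, Proposition \ref{p2} and Lemmas \ref{l2} and \ref{l3}(1) together show that
\begin{align}\label{4.4}
\text{every attainable proper cone satisfies \eqref{1.5}.}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm1}]
The tangent cone $C$ is attainable, so (1) follows from \eqref{4.4}.

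Summing \eqref{1.5} over $i$ gives $4\pi\le n\pi$, so $n\ge4$. If $n=4$, equality holds for every $i$. Hence $e_3=-e_1$ and $e_4=-e_2$. The balancing condition becomes $(m_1-m_3)e_1+(m_2-m_4)e_2=0$, so $m_1=m_3$ and $m_2=m_4$. Opposite arcs therefore join into geodesics of constant multiplicity. This proves (2).

For (3), take the tiling of Theorem \ref{thm3}. If it has one tile, then $C$ has six rays of multiplicity one. Otherwise every tile is a proper convex subset of $P(C)$ and so has perimeter less than six. All tiles are then rhombi, and Lemma \ref{l3}(2) shows that $C$ is a sum of lines. Either there are three lines of multiplicity one, or there are two lines with multiplicities two and one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $C^0=\sum_i[\R_+e_i^0]$ be a proper cone violating \eqref{1.5}. If no $\delta$ as in the statement existed, $C^0$ would be a limit of blow-downs of solutions of \eqref{1.4}. It would then be attainable, contradicting \eqref{4.4}.

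It remains to find, for each $k\ge3$, such a tuple $(e_i^0)$ in the closure of $\mathcal B_{2k}$. Given $s_1,\dots,s_k\in(-1,1)$ with $\sum_is_i=0$, the $2k$ unit vectors
\begin{align}
\Bigl(\pm\sqrt{1-s_i^2},\ s_i\Bigr),\qquad i=1,\dots,k,
\end{align}
have sum zero. They are pairwise distinct when the $s_i$ are, and distinct $s_i$ are dense among all admissible choices. So every such tuple lies in the closure of $\mathcal B_{2k}$. Take
\begin{align}
s_1=\dots=s_{k-1}=\frac1k,\qquad s_k=-\frac{k-1}k .
\end{align}
Put $\theta=\arcsin\frac1k$ and $\theta'=\arcsin\frac{k-1}k$. The resulting cone has four rays, with polar angles $-\theta'$, $\theta$, $\pi-\theta$ and $\pi+\theta'$. The two angles adjacent to the ray $\theta$ add up to $\pi-\theta+\theta'$. This exceeds $\pi$ because $k\ge3$, so \eqref{1.5} fails.
\end{proof}

\end{document}
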